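\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\textbf{On the local eigenvalue statistics for matrices with long memory and independent rows}}

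\bigskip
\textbf{Abstract}
\end{center}

Merlev\`ede and Peligrad showed that the sample covariance matrix of independent copies of a regular stationary sequence has the same limiting spectral distribution as its Gaussian counterpart. We prove that, under the same hypotheses, universality persists down to the scale of individual eigenvalues. The bulk spacings follow the GOE law and, outside a set of energies of vanishing measure, the rescaled eigenvalues converge to the $\Sine$ process. Only two moments are required, the dependence may decay arbitrarily slowly, and the spectral density may be unbounded on every interval.

We deduce this from a theorem on matrices with i.i.d.\ rows and general population covariance, whose main assumption is a central limit theorem, without rate, for the projections of one row on diffuse directions. That theorem also describes the eigenvectors. Its proof uses no comparison of the whole matrix with a Gaussian one and no quantitative estimate of dependence.

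\section{Introduction and the main result}

The spectrum of a large random matrix can be examined on two scales. On the global scale one asks for the limit of the empirical spectral distribution. On the local scale one asks how consecutive eigenvalues are spaced, and the prediction of Wigner, Dyson and Mehta is that the answer depends only on the symmetry of the matrix.

For sample covariance matrices the global question is understood in great generality. The theorem of Mar\v{c}enko and Pastur \cite{MaPa} extends to rows whose quadratic forms obey a law of large numbers; see Bai and Zhou \cite{BZ} and Yaskov \cite{Ya}. Merlev\`ede and Peligrad \cite{MP} treated rows drawn from an arbitrary regular stationary sequence with finite variance. Their result involves no rate, and therefore covers long memory.

Much more has been assumed on the local scale. Bulk universality for covariance matrices with independent entries was obtained in \cite{ESYY,TV,PY} under high moment conditions, and Aggarwal \cite{Ag} reached $2+\varepsilon$ moments for generalized Wigner matrices. For Hermitian matrices with correlated entries it is known when all moments exist and the dependence has finite range or decays at a prescribed speed \cite{Che,AEK,EKS,EHR}. For covariance matrices with dependent coordinates, local laws were proved in \cite{KY} for linear models and in \cite{FMPW,MM} under quantitative concentration of quadratic forms; see \cite{CL} for the largest eigenvalue. A regular sequence need not satisfy any assumption of this kind. Nor can one approximate it by a better sequence, as is done for the global law, since a fixed error in $\mathbb L^2$ moves the eigenvalues by many spacings.

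In Theorem \ref{main} we show that the hypotheses of \cite{MP} nevertheless imply the GOE statistics in the bulk. As far as we know, this is the first local universality theorem for stationary nonlinear rows that needs neither a rate nor a moment above the second.

The proof looks at a random energy and approximates only finitely many rows. A local law is obtained by following the resolvent along a planar Brownian path. Positivity of the imaginary part takes the place of large deviation bounds, in the spirit of the probabilistic proof of Kolmogorov's inequality for conjugate functions \cite{Da}. We then show that one row acts on the nearby eigenvectors as a Gaussian vector would. Integration by parts in that single row and exchangeability of the rows give the loop equations of the GOE. The limit is identified by the recent theorem of Bourgade and Huang \cite{BH}, which is the one deep result that we quote. Deriving loop equations from an equidistribution property of eigenvectors was proposed in \cite{BH} and carried out for polynomials of Wigner matrices by Guionnet, Huang and Wang \cite{GHW}. The description of microscopic limits by stationary Herglotz functions is due to Aizenman and Warzel \cite{AW}.

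\medskip

We write $|v|$ for the Euclidean norm, $\|A\|$ for the operator norm, $\Id$ for an identity matrix and $F^A$ for the empirical spectral distribution of $A$. Let $x_1,\dots,x_N$ be i.i.d.\ vectors in $\R^p$, which form the rows of the $N\times p$ matrix $\mathcal X$, and set
\[
B=\frac1N\mathcal X^T\mathcal X=\frac1N\sum_{i=1}^Nx_ix_i^T,\qquad K=\frac1N\mathcal X\mathcal X^T .
\]
These matrices have the same positive eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Throughout, $p/N\to c\in(0,\infty)$.

Given a probability $H\neq\delta_0$ on $[0,\infty)$ and $z$ in the upper half-plane $\C^+$, let $m(z)$ be the unique solution in $\C^+$ (see \cite{SB}) of
\begin{equation}\label{MPeq}
\Phi(m)=z,\qquad\text{where}\quad \Phi(w)=-\frac1w+c\int\frac{t}{1+tw}\,dH(t).
\end{equation}
By Silverstein and Choi \cite{SC}, $m$ extends continuously to $\C^+\cup(\R\setminus\{0\})$. It is the Stieltjes transform of a probability which has the continuous density $\rho=\pi^{-1}\im m$ away from $0$. The \emph{bulk} is the open set $\{E>0:\rho(E)>0\}$. It carries all the mass of this probability outside the origin. For $E$ in the bulk, put
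\[
\Xi_{N,E}=\sum_a\delta_{N\rho(E)(\lambda_a-E)} .
\]
We denote by $\Sine$ the bulk limit of the GOE, normalized to have intensity one. It is a simple, stationary and ergodic point process, whose gap distribution $\nu$ is the Gaudin--Mehta law \cite{Me}. Point processes are given the vague topology.

Let now $(X_k)_{k\in\mathbb Z}$ be a real stationary sequence, $\mathcal G_k=\sigma(X_j,\,j\le k)$ and $\mathcal G_{-\infty}=\bigcap_k\mathcal G_k$. The regularity conditions of \cite{MP} are
\begin{align}
\E(X_0|\mathcal G_{-\infty})&=0\quad\text{a.s.},\label{reg1}\\
\E(X_0X_k|\mathcal G_{-\infty})&=\E(X_0X_k)\quad\text{a.s., for all }k\in\mathbb Z.\label{reg2}
\end{align}
Both hold for a centered sequence with trivial $\mathcal G_{-\infty}$. Under \eqref{reg1} there is a spectral density $f$, normalized by $\E(X_0X_k)=\int_{-\pi}^{\pi}e^{\ii k\theta}f(\theta)d\theta$. We take for $H$ the law of $2\pi f(\theta)$, with $\theta$ uniform on $[-\pi,\pi]$. Then \eqref{MPeq} is the equation found in \cite{MP}.

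\begin{theorem}\label{main}
Let $(X_k)$ be stationary, with $0<\E X_0^2<\infty$, and assume \eqref{reg1} and \eqref{reg2}. Let the rows be independent copies of $(X_1,\dots,X_p)$, and let $I$ be a compact interval in the bulk.
\begin{enumerate}
\item[(i)] There are Borel sets $I_N\subset I$ with $\mathrm{Leb}(I\setminus I_N)\to0$ such that $\Xi_{N,E_N}$ converges in distribution to $\Sine$ for every choice of $E_N\in I_N$.
\item[(ii)] Weakly in probability,
\[
\frac1{\#\{a:\lambda_a\in I\}}\sum_{a:\,\lambda_a\in I}\delta_{N\rho(\lambda_a)(\lambda_{a+1}-\lambda_a)}\longrightarrow\nu .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{reg2} cannot be dropped, even for an ergodic sequence obeying the global law; see Section \ref{examples}. We do not prove that one can take $I_N=I$, and the theorem does not concern the edges of the spectrum.
\end{remark}

\section{Some general results for matrices with independent rows}

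Theorem \ref{main} is a particular case of a result in which stationarity plays no role. Let $x=x^{(N)}$ denote a generic row, and put $\Sigma=\E(xx^T)$ and $\varphi_N(v)=\E e^{\ii x^Tv}$.

\begin{condition}\label{cov}
$F^\Sigma$ converges weakly to some $H\ne\delta_0$, and $p^{-1}\Tr\Sigma\to\int t\,dH(t)<\infty$.
\end{condition}

The norm of $\Sigma$ need not be bounded. Call a sequence of random vectors $v=v_N\in\R^p$ \emph{diffuse} if, for some constant $C$ and with $v'$ an independent copy of $v$,
\[
\E(vv^T)\le\frac Cp\,\Id\qquad\text{and}\qquad p\,\E(v^Tv')^4\to0 .
\]
In any fixed orthonormal basis,
\begin{equation}\label{flat}
\E(v^Tv')^4=|\E v^{\otimes4}|^2\ge\frac1p\Big(\E\sum_jv_j^4\Big)^2 .
\end{equation}
So the coordinates of a diffuse vector are uniformly small with high probability.

\begin{condition}\label{clt}
For every diffuse sequence, $\E\big|\varphi_N(v)-\exp(-v^T\Sigma v/2)\big|\to0$.
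\end{condition}

This condition tolerates exceptional directions in which the central limit theorem fails, such as the direction of the partial sums of a long memory sequence. Let $u_a\in\R^p$ and $w_a\in\R^N$ be measurable choices of orthonormal eigenvectors of $B$ and $K$ for the eigenvalues $\lambda_a$. For $E$ in the bulk define
\[
\sigma^2(E)=\frac1{E|m(E)|^2},\qquad \alpha(E)=-1-\frac1{Em(E)} .
\]
Thus $1+\alpha=-\sigma^2\overline m$ and $\im\alpha=\sigma^2\im m$.

\begin{theorem}\label{general}
Under Conditions \ref{cov} and \ref{clt}, conclusions (i) and (ii) of Theorem \ref{main} hold. In addition:
\begin{enumerate}
\item[(iii)] Fix $k$, give the $w_a$ independent uniform signs, and mark the point of $\Xi_{N,E_N}$ with index $a$ by $\sqrt N(w_a(1),\dots,w_a(k))$. The sets $I_N$ can be chosen so that the marked process converges to $\Sine$ with i.i.d.\ standard Gaussian marks.
\item[(iv)] For every $\delta>0$, $N^{-1}\#\{a:\lambda_a\in I,\ |u_a^T\Sigma u_a-\sigma^2(\lambda_a)|>\delta\}\to0$ in probability.
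\end{enumerate}
\end{theorem}

Item (iv) says that the formula of Ledoit and P\'ech\'e \cite{LP} holds for most individual eigenvectors. We show in Section \ref{proofmain} that regular sequences satisfy the two conditions, so (iii) and (iv) apply to them as well.

The proof rests on two propositions. Set
\[
G(z)=(B-z)^{-1},\quad \widetilde G(z)=(K-z)^{-1},\quad m_N=\frac1N\Tr\widetilde G,\quad \alpha_N=\frac1N\Tr(\Sigma G).
\]
An \emph{admissible energy} is a random variable $E=E_N$, independent of the rows, which takes its values in a fixed compact interval $I$ of the bulk and has a density bounded uniformly in $N$. We write $y_a=N(\lambda_a-E)$ and $W_M=\{a:|y_a|\le M\}$.

\begin{proposition}\label{local}
Assume Conditions \ref{cov} and \ref{clt}. Let $E$ be admissible and $z=E+\ii\eta$, where $\eta\to0$ and $N\eta\to\infty$. Then $m_N(z)-m(E)$, $\widetilde G_{11}(z)-m(E)$ and $\alpha_N(z)-\alpha(E)$ tend to $0$ in probability.
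\end{proposition}

\begin{proposition}\label{vectors}
Assume Conditions \ref{cov} and \ref{clt}. Let $E$ be admissible and $M$ be fixed. Then
\begin{equation}\label{que}
d(E):=\sum_{a,b\in W_M}\big(u_a^T\Sigma u_b-\sigma^2(E)\one_{a=b}\big)^2\to0\quad\text{in probability}.
\end{equation}
If $x$ is an additional independent row, the bounded Lipschitz distance between the conditional law of $(x^Tu_a/\sigma(E))_{a\in W_M}$ given $(E,\mathcal X)$ and the standard Gaussian law tends to $0$ in probability.
\end{proposition}

\section{Examples}\label{examples}

Condition \ref{clt} has two stability properties. First, it passes from $x$ to $Ax$ when the deterministic $p\times p$ matrices $A$ have bounded norms. Indeed $A^Tv$ is diffuse with $v$, by the identity in \eqref{flat}. Second, it holds for $x$ if, for every $\varepsilon>0$, it holds for some $x'$ with $\limsup p^{-1}\E|x-x'|^2\le\varepsilon$. Indeed, replacing $x$ by $x'$ changes each of the two terms in the condition by at most $(v^TRv)^{1/2}$, where $R=\E(x-x')(x-x')^T$, and $\E(v^TRv)\le Cp^{-1}\Tr R$.

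\medskip
1. \textbf{Functions of i.i.d.\ variables.} Let $X_k=g(\varepsilon_{k-j},\,j\ge0)$ be centered, nonzero and square integrable, with $(\varepsilon_j)$ i.i.d. The tail field is trivial, so Theorem \ref{main} applies with no assumption on $g$. This includes fractional ARIMA processes, their nonlinear transforms, and GARCH processes with finite variance. Every even integrable $f\ge0$ with $\int\log f>-\infty$ is the spectral density of such a sequence. Two-sided functions $g(\varepsilon_{k-j},\,j\in\mathbb Z)$ are $\mathbb L^2$ limits of functions of finitely many innovations. They therefore have a spectral density and satisfy Condition \ref{clt}, so that Theorem \ref{general} covers them too.

\medskip
2. \textbf{Mixing sequences.} A strongly mixing sequence has a trivial tail field, whatever the speed of mixing. Theorem \ref{main} thus applies, for instance, to every nonzero centered square integrable function of a stationary aperiodic Harris chain.

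\medskip
3. \textbf{Linear models.} Let $x=\Sigma^{1/2}(\varepsilon_1,\dots,\varepsilon_p)^T$, where $(\varepsilon_j)$ is a regular white noise of variance one, for example an i.i.d.\ sequence. Let $\Sigma$ be any sequence of matrices satisfying Condition \ref{cov}. Truncating the eigenvalues of $\Sigma$ and using both stability properties, we see that Theorem \ref{general} applies.

\medskip
4. \textbf{The role of \eqref{reg2}.} We use a stationary form of an example of Adamczak \cite{Ad}. Let $X_k=\sqrt2\,\varepsilon_k\one_{\{k+U\text{ even}\}}$, with $\varepsilon_k$ i.i.d.\ standard normal and $U$ an independent fair bit. This ergodic martingale difference sequence satisfies \eqref{reg1} but not \eqref{reg2}. Given the bits of all rows, $B$ splits into two independent Wishart blocks, each of which has the Mar\v{c}enko--Pastur limit with parameter $c$. The global law is therefore the one given by \eqref{MPeq}. The local limit, however, is the superposition of two independent $\Sine$ processes of intensity $1/2$.

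\section{Proofs}

Conditions \ref{cov} and \ref{clt} are in force until Section \ref{proofmain}. We write $a\ll b$ if $a\le Cb$, where $C$ may depend on the parameters that are fixed at that point, but not on $N$. We split $\Sigma=\Sigma_{\le b}+\Sigma_{>b}$ according to the size of its eigenvalues. By Condition \ref{cov},
\[
\epsilon(b):=\limsup_N p^{-1}\Tr\Sigma_{>b}\to0\quad\text{as }b\to\infty .
\]

\subsection{Preparatory materials}

A \emph{Herglotz function} is a holomorphic function $h$ on $\C^+$ with $\im h\ge0$. We extend it by $h(\bar\zeta)=\overline{h(\zeta)}$. It has a representation
\[
h(\zeta)=c_0+c_1\zeta+\int\Big(\frac1{y-\zeta}-\frac y{1+y^2}\Big)d\mu(y),\qquad c_0\in\R,\ c_1\ge0 .
\]
Hence, for $\zeta,\omega$ in a compact subset of $\C^+$,
\begin{equation}\label{herg}
|h(\zeta)-h(\omega)|\ll\im h(\omega),\qquad |h'(\zeta)|\le\im h(\zeta)/\im\zeta .
\end{equation}
Random Herglotz functions are thus tight for locally uniform convergence as soon as their values at one point are tight. This convergence implies vague convergence of the measures $\mu$. The same applies, by polarization, to symmetric matrix functions with nonnegative imaginary part.

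The following is the case $\beta=1$ of \cite[Theorem 1.5]{BH}. A second proof is given by Riabov \cite[Corollary 2.8]{Ri}.

\begin{theorem}[Bourgade and Huang]\label{BH}
Let $h$ be a random Herglotz function whose measure $\mu$ is a locally finite sum of unit masses. Assume that its values have finite moments of all orders and that, for all $r\ge0$ and $\zeta,\omega_1,\dots,\omega_r\in\C\setminus\R$,
\[
\E\Big[\big(h(\zeta)^2+h'(\zeta)+1\big)\prod_{j=1}^rh(\omega_j)+2\sum_{j=1}^r\partial_{\omega_j}\frac{h(\zeta)-h(\omega_j)}{\zeta-\omega_j}\prod_{l\ne j}h(\omega_l)\Big]=0 .
\]
Then the atoms of $\mu$, divided by $\pi$, form a $\Sine$ process. (Difference quotients are extended holomorphically to the diagonal.)
\end{theorem}

Our first lemma is a law of large numbers for quadratic forms whose rank may grow arbitrarily slowly.

\begin{lemma}\label{quad}
Let $Q=Q_N$ be random, real, positive semidefinite and independent of $x$. If $\E Q\le(C/p)\Id$ and $\E\|Q\|\to0$, then $\E|x^TQx-\Tr(\Sigma Q)|\to0$.
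\end{lemma}

\noindent\textbf{Proof.} We have $\E\Tr(\Sigma Q)\le b\,\E\Tr Q+C\epsilon(b)+o(1)$, so we may assume that $\E\Tr Q$ stays away from $0$. Tilt the law of $Q$ by the density $\Tr Q/\E\Tr Q$ and replace $Q$ by $Q/\Tr Q$. The hypotheses are preserved, so we may also assume $\Tr Q=1$. Then $\vartheta=\Tr(\Sigma Q)\le b+\Tr(\Sigma_{>b}Q)$ is uniformly integrable.

Let $g$ be an independent standard Gaussian vector and $v=Q^{1/2}g$. With primes denoting independent copies,
\[
p\,\E(v^Tv')^4\le9p\,\E(\Tr QQ')^2\le9p\,\E\big(\|Q\|\Tr QQ'\big)\le9C\,\E\|Q\|\to0 .
\]
So $v$ is diffuse. Moreover $\E|v^T\Sigma v-\vartheta|\le b(2\E\|Q\|)^{1/2}+2C\epsilon(b)+o(1)$, whence $v^T\Sigma v-\vartheta\to0$ in $\mathbb L^1$. Apply Condition \ref{clt} to $\sqrt{2t}\,v$ and integrate over $g$. This gives
\[
\E(e^{-tx^TQx}|Q)-e^{-t\vartheta}\to0\quad\text{in }\mathbb L^1 .
\]
Taking $t=1,2$, we get $\E(e^{-x^TQx}-e^{-\vartheta})^2\to0$. Hence $x^TQx-\vartheta\to0$ in probability. This difference is centered, so $\E|x^TQx-\vartheta|=2\E(\vartheta-x^TQx)^+$, which tends to $0$ by uniform integrability of $\vartheta$. \hfill$\lozenge$

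\medskip
By linearity, if $A$ is a complex random matrix independent of $x$ and $\|A\|\le C$, then
\begin{equation}\label{fullrank}
N^{-1}\E|x^TAx-\Tr(\Sigma A)|\to0 .
\end{equation}
In particular $|x|^2/N$ is uniformly integrable.

Let $Z$ be a planar Brownian motion started at $z_0\in\C^+$, independent of everything else. Let $T$ be the first time at which $\im Z=\eta$, where $0<\eta<\im z_0$ may depend on $N$. Put $\|h\|_*=\sup_{t\le T}|h(Z_t)|$, and write $h_N\simeq h_N'$ when $\|h_N-h'_N\|_*\to0$ in probability.

\begin{lemma}\label{brown}
(a) If $h$ is Herglotz, $\PP(\|h\|_*>\Lambda)\le C|h(z_0)|/\Lambda$ with $C$ universal.

(b) Let $h_N$ be random holomorphic functions on $\C^+$. If $h_N(z_0)$ and $\sup_{t\le T}(\im h_N(Z_t))^-$ tend to $0$ in probability, then $h_N\simeq0$.

(c) Let $h_{N,1},\dots,h_{N,N}$ be random Herglotz functions, and let $h_N$ be random and holomorphic, the law of $(h_{N,i},h_N)$ not depending on $i$. Assume that $\|h_N\|_*$ is tight, that $h_{N,1}\simeq h_N$, and that $\E|h_{N,1}(z_0)-h_N(z_0)|\to0$. Then $N^{-1}\sum_ih_{N,i}\simeq h_N$.
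\end{lemma}

\noindent\textbf{Proof.} Given $h$, the process $h(Z_t)-h(z_0)$ is a time-changed planar Brownian motion started at $0$. Such a motion reaches the circle of radius $\Lambda$ before the line $\{\im=-\delta\}$ with probability at most $C\delta/\Lambda$. This proves (a) and (b).

For (c), the proportion $\vartheta_N$ of indices with $\|h_{N,i}-h_N\|_*>\delta$ tends to $0$ in probability. For these indices we use only $\im h_{N,i}\ge0$. Along the path we get
\[
\im\Big(N^{-1}\sum_ih_{N,i}-h_N\Big)\ge-\delta-\vartheta_N\|h_N\|_*,
\]
and (b) applies. \hfill$\lozenge$

\medskip
Finally we recall some resolvent identities. A superscript $[k]$ means that the first $k$ rows are deleted, the normalization $1/N$ being kept. With $q=N^{-1}x_1^TG^{[1]}x_1$,
\begin{equation}\label{rankone}
G=G^{[1]}-\frac{G^{[1]}x_1x_1^TG^{[1]}}{N(1+q)},\qquad \widetilde G_{11}=-\frac1{z(1+q)} .
\end{equation}
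Consequently $|1+q|^{-1}\le|z|/\im z$, and the trace norm of $G-G^{[1]}$ is at most $1/\im z$. More generally, if $Y=(N^{-1}x_i^TG^{[k]}x_j)_{i,j\le k}$, Schur's formula gives
\begin{equation}\label{schur}
(\widetilde G_{ij})_{i,j\le k}=-\frac1z(\Id+Y)^{-1},\qquad \det(K-z)=(-z)^k\det(\Id+Y)\det(K^{[k]}-z).
\end{equation}

\subsection{Proof of Proposition \ref{local}}

The function $\Omega(z)=-1/(z(1+\alpha_N(z)))$ is Herglotz, since $z\alpha_N(z)$ is. For a complex matrix $A$ put
\[
D_A=\frac1N\Tr\big[A\big(\Id+z(\Id+\Omega\Sigma)G\big)\big]=\frac1N\Tr(ABG)-\frac{N^{-1}\Tr(A\Sigma G)}{1+\alpha_N}.
\]
Let $\Phi_N(w)=-1/w+N^{-1}\Tr\Sigma(\Id+w\Sigma)^{-1}$. Then $\Phi_N\to\Phi$ locally uniformly on $\C^+$, and
\begin{equation}\label{selfc}
D_{\Sigma(\Id+\Omega\Sigma)^{-1}}=\Phi_N(\Omega)-z .
\end{equation}

\step{Step 1: The global law.}
Fix $z\in\C^+$ and deterministic matrices $A$ of bounded norm. By \eqref{rankone} and exchangeability, $N^{-1}\Tr(ABG)$ is an average of $N$ variables distributed as $N^{-1}x_1^TG^{[1]}Ax_1/(1+q)$. By \eqref{fullrank} and the trace norm bound, applied after truncating $\Sigma$,
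\[
N^{-1}x_1^TG^{[1]}Ax_1-N^{-1}\Tr(A\Sigma G)\to0\quad\text{and}\quad q-\alpha_N\to0\quad\text{in }\mathbb L^1 .
\]
Hence $D_A\to0$, $\widetilde G_{11}-\Omega\to0$ and $m_N-\Omega\to0$ in $\mathbb L^1$.

The variable $\Omega$ stays in a compact subset of $\C^+$, and $|D_A|\ll\|A\|$. Using a finite net for the values of $\Omega$ in \eqref{selfc}, we get $\Phi(\Omega)\to z$. By uniqueness in \eqref{MPeq}, $\Omega$ and $m_N$ tend to $m(z)$ in probability. Replacing $A$ by $A(\Id+m\Sigma)^{-1}$, we also obtain
\begin{equation}\label{global}
N^{-1}\E|\Tr A(G-\Pi)|\to0,\qquad\text{where }\Pi=-z^{-1}(\Id+m(z)\Sigma)^{-1}.
\end{equation}

\step{Step 2: The same relations along a Brownian path.}
Fix $z_0\in\C^+$, and let $\eta$ be as in the proposition. Let $A$ be deterministic, real, symmetric and of bounded norm. Consider
\[
h(z)=N^{-1}\big(x_1^TAG^{[1]}Ax_1-\Tr(A\Sigma AG^{[1]})\big).
\]
Then $\im h(Z_T)=x_1^TQx_1-\Tr(\Sigma Q)$ with $Q=N^{-1}A\im G^{[1]}(Z_T)A$. We have $\|Q\|\ll1/(N\eta)$. By harmonicity, $\E Q=N^{-1}A\,\E\im G^{[1]}(z_0)A$, which has norm $O(1/N)$. Lemma \ref{quad} yields $\E|\im h(Z_T)|\to0$, and Doob's inequality gives $\|\im h\|_*\to0$ in probability. Since $h(z_0)\to0$ by \eqref{fullrank}, Lemma \ref{brown}(b) shows that $h\simeq0$.

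We may replace $G^{[1]}$ by $G$ in the trace. For $\Sigma_{\le b}$ the error is $O(b/(N\eta))$. For $\Sigma_{>b}$ both normalized traces are Herglotz functions of size $O(\epsilon(b))+o(1)$ at $z_0$, and Lemma \ref{brown}(a) applies. After polarization we have, for two such matrices $A$ and $A'$,
\begin{equation}\label{pathquad}
N^{-1}x_1^TAG^{[1]}A'x_1\simeq N^{-1}\Tr(A'\Sigma AG).
\end{equation}
By Lemma \ref{brown}(a) and polarization, the right side has a tight norm $\|\cdot\|_*$. So do $\Omega$ and the function $z$. In particular $q\simeq\alpha_N$, whence $\widetilde G_{11}\simeq\Omega$. Lemma \ref{brown}(c) then gives
\begin{equation}\label{pathm}
m_N\simeq\widetilde G_{11}\simeq\Omega .
\end{equation}

Next apply Lemma \ref{brown}(c) to the Herglotz functions $N^{-1}x_i^TAGAx_i$. By \eqref{rankone} and \eqref{pathquad}, the first of them is $\simeq$ the right side of
\[
\frac1N\Tr(ABAG)\simeq\frac1N\Tr(A\Sigma AG)-\frac{(N^{-1}\Tr(A\Sigma G))^2}{1+\alpha_N}.
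\]
The convergence at $z_0$ holds in $\mathbb L^1$ because $|x_1|^2/N$ is uniformly integrable. The lemma therefore proves the displayed relation. Write it for $\Id+A$ and for $\Id-A$, and subtract. We obtain $D_A\simeq0$. By linearity this remains true for deterministic complex symmetric $A$ of bounded norm.

\step{Step 3: End of the proof.}
Fix $E_0\in I$ and take $z_0=E_0+\ii\eta_0$. Put $m_0=m(E_0)$, $v_0=\im m_0$ and $\Theta=\Sigma(\Id+m_0\Sigma)^{-1}$, so that $\|\Theta\|\le1/v_0$. When $|\Omega-m_0|\le v_0/4$, \eqref{selfc} reads
\[
\Phi_N(\Omega)-z=\sum_{j\ge0}(m_0-\Omega)^jD_{\Theta^{j+1}} .
\]
Each term is $\simeq0$ by Step 2. The matrices $\Theta^j$ and $\Theta^j\Sigma$ are combinations of four positive semidefinite matrices with traces $O(Nv_0^{-j})$. By Lemma \ref{brown}(a), with probability $1-O(1/\Lambda)$,
\[
\|N^{-1}\Tr(\Theta^jG)\|_*+\|N^{-1}\Tr(\Theta^j\Sigma G)\|_*\le\Lambda(2/v_0)^j\quad\text{for all }j\ge1 .
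\]
The tails of the series are thus uniformly small. Hence $\Phi(\Omega(Z_t))-Z_t\to0$ in probability, uniformly over the times $t\le T$ at which $|\Omega(Z_t)-m_0|\le v_0/4$.

The holomorphic function $\Phi$ is not constant. So there are arbitrarily small $r$ for which $|\Phi-E_0|\ge2\kappa_r>0$ on the circle $|w-m_0|=r$. For small $\eta_0$, Step 1 puts $\Omega(z_0)$ inside this circle with probability tending to one. Also $Z$ stays within $\kappa_r$ of $E_0$ until time $T$ with probability $1-O(\eta_0/\kappa_r)$. On these events $\Omega(Z_t)$ cannot reach the circle, except with probability $o(1)$. Therefore
\[
\lim_{\eta_0\to0}\limsup_N\PP(|\Omega(Z_T)-m_0|>r)=0 .
\]

Let $p_N(E)$ be the probability that one of the three differences in the proposition exceeds $\delta$ in modulus at a deterministic $E\in I$. The law of $\re Z_T$ has density $P_{\eta_0-\eta}(\cdot-E_0)$, where $P$ is the Poisson kernel. By \eqref{pathm}, the definition of $\Omega$ and the continuity of $m$,
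\[
\lim_{\eta_0\to0}\limsup_N\int_Ip_N(E)P_{\eta_0-\eta}(E-E_0)\,dE=0\qquad\text{for each }E_0\in I .
\]
Integrate over $E_0\in I$. Since $\int_IP_{\eta_0-\eta}(E-E_0)dE_0\ge1/4$ for $E\in I$ and small $\eta_0$, we get $\int_Ip_N\to0$. \hfill$\lozenge$

\subsection{Proof of Proposition \ref{vectors}}

We begin with conventions that are also used in Section \ref{proofgeneral}. The matrix $B^{[k]}$ is $(N-k)/N$ times the sample covariance matrix of $N-k$ rows, and $EN/(N-k)$ is admissible if $E$ is. Our statements, being proved for all models satisfying the two conditions, are therefore unaffected by deleting or adding a fixed number of rows.

In sums involving $u_a$, we include the zero eigenvalues of $B$. In the other sums we include those of $K$. The two lists differ by $O(N)$ zeros, which lie outside $W_M$ for large $N$. Write $C_{ab}=u_a^T\Sigma u_b$. Integrating over $E$ and using $\Tr\Sigma\ll N$, we get
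\begin{equation}\label{tails}
\E\sum_{a\in W_M}(1+C_{aa})\ll M,\qquad \E\sum_{a\notin W_M}\frac{1+C_{aa}}{y_a^2}\ll\frac1M,
\end{equation}
with constants independent of $M$.

For fixed $k$ we regard $Y$ as a function of $\zeta$, where $z=E+\zeta/N$, and we set
\[
s_N(\zeta)=m_N(z)=\sum_a\frac1{y_a-\zeta},\qquad R_N(\zeta)=(\widetilde G_{ij}(z))_{i,j\le k}.
\]
We write $U\approx V$ if $\lim_{L\to\infty}\limsup_N\PP(|U-V|>\delta)=0$ for every $\delta>0$. We abbreviate $m=m(E)$, $\sigma=\sigma(E)$ and $\alpha=\alpha(E)$.

Let $\mathcal S$ be the $\sigma$-field generated by $E$ and the eigenvalues of $K$. Given $\mathcal S$, the law of $K$ is invariant under simultaneous permutations of rows and columns. Since $\sum_{i,j}|\widetilde G_{ij}|^2=N\im m_N/\im z$, it follows that
\begin{equation}\label{ward}
\E(\widetilde G_{11}(z)|\mathcal S)=s_N(\zeta),\qquad \E\big(|\widetilde G_{12}(z)|^2\big|\mathcal S\big)\le\frac N{N-1}\,\frac{\im s_N(\zeta)}{\im\zeta}.
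\end{equation}
Together with Proposition \ref{local} and \eqref{schur}, this gives
\begin{equation}\label{far}
s_N(\ii L)\approx m,\qquad R_N(\ii L)\approx m\Id,\qquad Y(\ii L)\approx\alpha\Id .
\end{equation}
The first relation also holds at $\ii tL$ for each $t>0$. Vitali's theorem, applied to $\omega\mapsto s_N(L\omega)$, then gives $Ls_N'(\ii L)\approx0$. The same argument applies to $\zeta\mapsto\alpha_N(E+\zeta/N)$.

\step{Step 1: Delocalization.}
We claim that, for any sequence of deterministic orthonormal bases $(e_j)$,
\begin{equation}\label{deloc}
\frac1N\E\sum_{a:\lambda_a\in I}\sum_j(u_a^Te_j)^4\to0 .
\end{equation}
Fix $z\in\C^+$, and let $\gamma$ and $\gamma^{[1]}$ be the diagonals of $G$ and $G^{[1]}$ in this basis. The Efron--Stein inequality gives $\E|\gamma-\E\gamma|^2\le N\E|\gamma-\gamma^{[1]}|^2$. By \eqref{rankone},
\[
\|\gamma-\gamma^{[1]}\|_{\ell^1}\ll1,\qquad \|\gamma-\gamma^{[1]}\|_{\ell^\infty}\ll1\wedge\max_jN^{-1}|e_j^TG^{[1]}x_1|^2 .
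\]
Divide the basis into $r$ groups of nearly equal size. The sum of $N^{-1}|e_j^TG^{[1]}x_1|^2$ over a group is a form $x_1^TQx_1$ with $\|Q\|\ll1/N$ and $\Tr Q\ll1/r$. By Lemma \ref{quad}, it is $O(b/r+\epsilon(b))$ up to a term tending to $0$ in probability. Letting $r$ and then $b$ tend to infinity, we see that the maximum tends to $0$ in probability. Thus $\E|\gamma-\E\gamma|^2=o(N)$.

Now use \eqref{global}, with $A$ diagonal in the basis and having suitable entries of modulus one. It shows that $\sum_j|\E\gamma_j-e_j^T\Pi e_j|=o(N)$. Hence $\sum_j\E|e_j^T(G-\Pi)e_j|=o(N)$.

For $z\in I+\ii(0,1]$ we have $\|\Pi(z)\|\le|m(z)|/(|z|\im m(z))\le C_I$. Let $(E_l)$ be a finite $\eta$-net of $I$ and $z_l=E_l+\ii\eta$. Then
\[
\sum_{a:\lambda_a\in I}(u_a^Te_j)^4\le\max_{a:\lambda_a\in I}(u_a^Te_j)^2\le2\eta\Big(C_I+\sum_l|e_j^T(G-\Pi)(z_l)e_j|\Big).
\]
Summing over $j$, and letting $N\to\infty$ and then $\eta\to0$, we obtain \eqref{deloc}.

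\step{Step 2: Gaussian projections.}
Fix $t_1,\dots,t_r\in\R$. Let $v=\sum_jt_ju_{a_j}$, where $a_j$ is the $j$-th element of $W_M$ and missing terms are omitted. Given the rows, each index belongs to $W_M$ with probability $O(1/N)$. Hence $\|\E(vv^T)\|\ll1/N$. For an independent copy,
\[
p\,\E(v^Tv')^4\ll\frac p{N^2}\,\E\sum_{a:\lambda_a\in I'}\sum_b(u_a^Tu_b')^4\to0 .
\]
Here $I'$ is a slightly larger interval in the bulk, and we used \eqref{deloc} in the basis $(u'_b)$. So $v$ is diffuse.

By \eqref{tails}, the size and the trace of $(C_{ab})_{a,b\in W_M}$ are tight. Condition \ref{clt} and L\'evy's continuity theorem now show that the conditional law of $(x^Tu_a)_{a\in W_M}$ is asymptotically the centered Gaussian law with this covariance. It remains to prove \eqref{que}.

\step{Step 3: Identification of the covariance.}
We may take $E$ uniform on $I$ and prove \eqref{que} for $B^{[2]}$. In this step $k=2$, and $y_a,u_a,C_{ab}$ refer to $B^{[2]}$. Put $\phi_a=L/(y_a^2+L^2)$, so that
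\[
\im Y_{12}(\ii L)=\sum_a\phi_a(x_1^Tu_a)(x_2^Tu_a).
\]
We estimate the size of this variable in two ways.

For the upper bound, let $J$ be the real symmetric matrix $\im\big(e^{\ii\theta}\widetilde G(E+\ii L/N)\big)$, where $e^{\ii\theta}=|m|^2/m^2$. By exchangeability,
\[
\E(LJ_{12}^2|\mathcal S)\le\frac{L\Tr J^2}{N(N-1)}=\frac N{2(N-1)}\Big(\im s_N(\ii L)-L\re\big(e^{2\ii\theta}s_N'(\ii L)\big)\Big)\approx\frac{\im m}2 .
\]
By \eqref{schur}, $Y_{12}=z\det(\Id+Y)\widetilde G_{12}$, and $z\det(\Id+Y(\ii L))\approx\sigma^2e^{\ii\theta}$ by \eqref{far}. In view of \eqref{ward}, this gives $\sqrt L\im Y_{12}(\ii L)\approx\sigma^2\sqrt LJ_{12}$. With $V_0=\sigma^4\im m/2$ we get, for every $\Lambda$,
\begin{equation}\label{upper}
\limsup_L\limsup_N\E\big[\Lambda\wedge L(\im Y_{12}(\ii L))^2\big]\le\E V_0 .
\end{equation}

For the lower bound, fix $L$. By \eqref{tails} and Step 2, replacing $x_1,x_2$ by independent $\mathcal N(0,\Sigma)$ vectors changes the expectation in \eqref{upper} by $o(1)$. After this replacement, $U=L(\im Y_{12}(\ii L))^2$ has, given $E$ and $B^{[2]}$, the mean
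\[
V=L\sum_{a,b}\phi_a\phi_bC_{ab}^2
\]
and a second moment at most $9V^2$. Use $\Lambda\wedge U\ge U-U^2/\Lambda$, after scaling $U$ down if $V>\sqrt\Lambda$. The conditional mean of $\Lambda\wedge U$ is then at least $(1-9/\sqrt\Lambda)(V\wedge\sqrt\Lambda)$. Letting $\Lambda\to\infty$ in \eqref{upper}, we obtain
\begin{equation}\label{Vbound}
\limsup_L\limsup_N\E(V\wedge\Lambda')\le\E V_0\qquad\text{for every }\Lambda'.
\end{equation}

If $h(\zeta)=\sum_ac_a/(y_a-\zeta)$ with real $c_a$, then $2L\sum_ac_a\phi_a^2=\im h(\ii L)-L\re h'(\ii L)$. Hence
\[
L\sum_a\phi_a^2\approx\tfrac12\im m,\qquad L\sum_a\phi_a^2C_{aa}\approx\tfrac12\im\alpha=\tfrac12\sigma^2\im m .
\]
Expanding the square, we deduce that
\[
\Delta:=L\sum_{a,b}\phi_a\phi_b(C_{ab}-\sigma^2\one_{a=b})^2\approx V-V_0 .
\]
Since $\Delta\ge0$, \eqref{Vbound} with $\Lambda'=1+\sup_IV_0$ forces $\Delta\approx0$.

Finally, $\phi_a\ge1/(2L)$ on $W_L$. A given pair of indices belongs to the window of $E+t/N$ for a set of $t$ of measure at most $2M$. Thus, for $L\ge2M$,
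\[
\frac1L\int_{-L/2}^{L/2}d(E+t/N)\,dt\le16M\Delta+o_{\PP}(1),
\]
where the last term accounts for the variation of $\sigma^2$. The law of $E+t/N$ is within $o(1)$ of that of $E$ in total variation. By concavity of $1\wedge\cdot$, it follows that $\E(1\wedge d(E))\to0$. \hfill$\lozenge$

\subsection{Proof of Theorem \ref{general}}\label{proofgeneral}

Let $E=E_N$ be admissible. By \eqref{far}, $(E,s_N,R_N)$ is tight. We denote a subsequential limit by $(E,s,R)$. In probability, as $L\to\infty$,
\begin{equation}\label{infinity}
s(\ii L)\to m,\qquad R(\ii L)\to m\Id .
\end{equation}
The measure of $s$ is a vague limit of counting measures, hence a locally finite sum of unit masses.

\step{Step 1: Replacement of $k$ rows.}
In Steps 1 and 3, $y_a$ and $u_a$ refer to the sample without its first $k$ rows, and $s^{[k]}(\zeta)=\sum_a(y_a-\zeta)^{-1}$. Let $g_a$ be independent standard Gaussian vectors in $\R^k$, independent of everything else. Put
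\[
F(\zeta)=\sigma^{-2}(\Id+Y(\zeta)),\qquad F^\circ(\zeta)=-2(\re m)\Id+\sum_a\frac{g_ag_a^T}{y_a-\zeta}.
\]
By \eqref{far}, $F(\ii L)\approx-\overline m\Id$. The conditional mean of $F^\circ(\ii L)$ is $(s^{[k]}(\ii L)-2\re m)\Id$, and its entries have conditional variance at most $2\im s^{[k]}(\ii L)/L$. So $F^\circ(\ii L)\approx-\overline m\Id$ too.

With $\xi_a=(x_i^Tu_a/\sigma)_{i\le k}$ we have
\[
F(\zeta)-F(\ii L)=\sum_a\xi_a\xi_a^T\Big(\frac1{y_a-\zeta}-\frac1{y_a-\ii L}\Big),
\]
and the same formula holds for $F^\circ$ with $g_a$ in place of $\xi_a$. For fixed $\zeta$ and $L$, the terms outside $W_M$ contribute $O(1/M)$ in $\mathbb L^1$, by \eqref{tails}. On $W_M$, Proposition \ref{vectors} allows us to replace $\xi_a$ by $g_a$. Letting $N$, $M$ and $L$ tend to infinity in this order, we find that $(E,s^{[k]},F)$ and $(E,s^{[k]},F^\circ)$ have the same subsequential limits. Moreover, the law of such a limit is determined by the limiting law of $(E,s^{[k]})$.

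The limit of $F$ tends to $-\overline m\Id$ at infinity. Its imaginary part is therefore positive definite throughout $\C^+$, and inversion is continuous at this limit. By \eqref{schur}, $(E,s,R)$ is also the limit in distribution of $(E,s^\circ,R^\circ)$, where
\begin{equation}\label{model}
s^\circ=s^{[k]}-(\log\det F^\circ)',\qquad R^\circ=-|m|^2(F^\circ)^{-1}.
\end{equation}
In Steps 2 to 4 we take $k=1$.

\step{Step 2: No mass is lost in the limit.}
We show that $\im R_N(\ii)$ is uniformly integrable. It suffices to do so for $E$ uniform on $I$. By \eqref{ward} and the global law,
\[
\E\im R_N(\ii)=\E\im m_N(E+\ii/N)\to\E\im m .
\]
For this choice of $E$, the law of any limit $R$ is invariant under real translations of $\zeta$. By \eqref{infinity}, its representation has no linear term, so $\im R(\ii L)$ is a Poisson average of $\im R(\cdot+\ii)$. Hence $\E\im R(\ii)=\E\im R(\ii L)$. Letting $L\to\infty$, Fatou's lemma gives $\E\im R(\ii)\ge\E\im m$. The nonnegative variables $\im R_N(\ii)$ thus converge in mean as well as in distribution along the subsequence, which proves the claim.

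By \eqref{ward}, $\im s_N(\ii)$ is uniformly integrable too, and so is $\#W_M\ll\im s_N(\ii)$. For any admissible $E$, \eqref{herg} now allows us to pass to the limit in \eqref{ward} for differences:
\begin{equation}\label{diff}
\E\big(R(\zeta)-R(\omega)\,\big|\,E,s\big)=s(\zeta)-s(\omega),\qquad\zeta,\omega\in\C^+ .
\end{equation}

\step{Step 3: Integration by parts in one row.}
Let $\kappa=\frac12\min_I\im m$ and $L\ge12/\kappa$. By \eqref{herg} and \eqref{model}, $|s^\circ(\ii L)-s^{[1]}(\ii L)|\le1/L$. So $\im s^\circ(\ii L)\ge\kappa$ implies $\sum_a\phi_a=\im s^{[1]}(\ii L)\ge\kappa/2$, where $\phi_a=L/(y_a^2+L^2)\le1/L$. On the latter event, which does not depend on the $g_a$,
\[
\E_g\,e^{-t\im F^\circ(\ii L)}=\prod_a(1+2t\phi_a)^{-1/2}\le(1+2t/L)^{-\kappa L/4}\le(1+\kappa t/6)^{-3}.
\]
Integrating against $t\,dt$, we obtain
\begin{equation}\label{L2}
\E\big[|R^\circ(\ii L)|^2\one\{\im s^\circ(\ii L)\ge\kappa\}\big]\le C,
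\end{equation}
with $C$ independent of $N$ and $L$.

Consequently $R(\ii L)\one_{\mathcal A_L}$ is bounded in $\mathbb L^2$, where $\mathcal A_L=\{|s(\ii L)-m|<\kappa\}$. Let $\Theta$ be a bounded function of $(E,s)$ that vanishes outside some $\mathcal A_{L_0}$, with $L_0\ge12/\kappa$. By \eqref{diff} and \eqref{infinity},
\[
\E\big[(R-s)(\zeta)\Theta\one_{\mathcal A_L}\big]=\E\big[(R-s)(\ii L)\Theta\one_{\mathcal A_L}\big]\to0\quad\text{as }L\to\infty .
\]
Since $\PP(\mathcal A_L)\to1$, we conclude that
\begin{equation}\label{mean}
\E[R(\zeta)\Theta]=\E[s(\zeta)\Theta].
\end{equation}
This extends to the lower half-plane by conjugation, and to derivatives and difference quotients by Cauchy's formula.

Consider now test functions
\begin{equation}\label{test}
\Psi=\psi(E)\,\Psi_0\big(s(\omega_1),\dots,s(\omega_r)\big)\,\chi\big(s(\ii L)-m\big).
\end{equation}
Here $\omega_j\in\C^+$, $\psi$ is continuous, and $\Psi_0$ is smooth with compact support. The function $\chi$ is smooth, supported in $\{|w|\le\kappa/2\}$ and equal to $1$ near $0$. We view $\Psi$ as a function of the variables $s(\omega)$, where $\omega$ ranges over $\omega_1,\dots,\omega_r,\ii L$ and their conjugates, and we denote its Wirtinger derivatives by $\Psi_\omega$. For a holomorphic $h$ put
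\[
\mathcal L_\zeta(h,\Psi)=2\sum_\omega\Psi_\omega\,\partial_\omega\frac{h(\zeta)-h(\omega)}{\zeta-\omega}.
\]

Evaluate $\Psi$ at $s^\circ$. Let $h=1/F^\circ$ and $\mathcal D=\sum_ag_a(y_a-\zeta)^{-1}\partial_{g_a}$. We have $1+2(\re m)h(\zeta)=\sum_ag_a^2h(\zeta)/(y_a-\zeta)$, so Gaussian integration by parts gives
\[
\E\big[(1+2(\re m)h(\zeta))\Psi\big]=\E\big[s^{[1]}(\zeta)h(\zeta)\Psi+\mathcal D(h(\zeta)\Psi)\big].
\]
This is legitimate. Indeed, for fixed $(y_a)$, $h(\zeta)\Psi$ is smooth in $g\neq0$, and each $g_a\partial_{g_a}(h(\zeta)\Psi)$ is bounded by a constant times the integrable variable $|h(\ii L)|\one\{\im s^\circ(\ii L)\ge\kappa\}$. Direct computation gives
\[
\mathcal DF^\circ(\omega)=2\,\frac{F^\circ(\zeta)-F^\circ(\omega)}{\zeta-\omega},\qquad\mathcal Dh(\zeta)=2h'(\zeta),\qquad h(\zeta)\,\mathcal Ds^\circ(\omega)=2\,\partial_\omega\frac{h(\zeta)-h(\omega)}{\zeta-\omega}.
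\]
Also $s^{[1]}=s^\circ-h'/h$. Substituting, and multiplying $\psi$ by $-|m|^2$, we arrive at the exact identity
\begin{equation}\label{ibp}
\E\Big[\big((s^\circ-2\re m)R^\circ+(R^\circ)'+|m|^2\big)(\zeta)\,\Psi+\mathcal L_\zeta(R^\circ,\Psi)\Big]=0 .
\end{equation}

\step{Step 4: The loop equations.}
By \eqref{herg} and \eqref{L2}, the integrand in \eqref{ibp} is bounded in $\mathbb L^2$. So \eqref{ibp} holds for $(E,s,R)$. It is affine in $R$, and \eqref{mean} allows us to replace $R$ by $s$:
\begin{equation}\label{loop}
\E\Big[\big((s(\zeta)-\re m)^2+(\im m)^2+s'(\zeta)\big)\Psi+\mathcal L_\zeta(s,\Psi)\Big]=0 .
\end{equation}
Let $L\to\infty$. The last factor in \eqref{test} tends to $1$ in probability. By \eqref{herg}, the terms of $\mathcal L_\zeta$ with $\omega=\pm\ii L$ are $O(L^{-2})$. Thus \eqref{loop} holds for $\Psi=\psi\Psi_0$.

We next check that $S=s(\ii)$ has all moments. Suppose that $\E|S|^j<\infty$, which is true for $j=0$. In \eqref{loop} take $\zeta=\ii$ and
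\[
\Psi=\overline S^{\,2}(1+|S|^2)^{(j-3)/2}\chi(S/\Lambda),\qquad 0\le\chi\le1 .
\]
By \eqref{herg}, all terms other than $S^2\Psi$ are $O((1+|S|)^j)$, uniformly in $\Lambda\ge1$. Since $S^2\Psi\ge0$, letting $\Lambda\to\infty$ gives $\E|S|^{j+1}<\infty$. By \eqref{herg} again, $s$ has all moments locally uniformly, and \eqref{loop} extends to polynomials $\Psi_0$.

As $\psi$ is arbitrary, \eqref{loop} holds conditionally on $E$. More precisely, for almost every $E$ it holds for all monomials and all rational values of the spectral parameters, and then for all values by continuity and conjugation. For such an $E$, the function
\[
\omega\mapsto\frac{s(\omega/\im m)-\re m}{\im m}
\]
satisfies the hypotheses of Theorem \ref{BH}. Since $\im m=\pi\rho(E)$, the poles of $s$ multiplied by $\rho(E)$ form, given $E$, a $\Sine$ process. We have proved that
\begin{equation}\label{conv}
\Xi_{N,E_N}\text{ converges in distribution to }\Sine\text{ for every admissible }E_N .
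\end{equation}

\step{Step 5: End of the proof.}

\emph{Item (i).} Let $\Gamma$ be a bounded continuous real functional. The function $E\mapsto\E\Gamma(\Xi_{N,E})-\E\Gamma(\Sine)$ tends to $0$ in measure on $I$. Otherwise, along a subsequence, it would have a constant sign and modulus at least $\delta$ on a set of measure at least $\delta$. Taking $E_N$ uniform on this set would contradict \eqref{conv}. A diagonal argument over a countable convergence determining family of functionals now produces the sets $I_N$.

\emph{Item (ii).} Let $\gamma$ be continuous with compact support on $[0,\infty)$. For a configuration $\Xi$, let $\Gamma_L(\Xi)$ be $L^{-1}$ times the sum, over the points of $\Xi$ in $[0,L]$, of $\gamma$ evaluated at the gap to the next point. Take $E$ uniform on $I$. By \eqref{conv}, the uniform integrability of $\#W_M$ and the ergodic theorem for $\Sine$,
\[
\lim_L\limsup_N\E\Big|\Gamma_L(\Xi_{N,E})-\int\gamma\,d\nu\Big|=0 .
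\]
For fixed $L$, Fubini's theorem and the continuity of $\rho$ give
\[
\int_I\Gamma_L(\Xi_{N,E})\rho(E)\,dE=\frac1N\sum_{a:\lambda_a\in I}\gamma\big(N\rho(\lambda_a)(\lambda_{a+1}-\lambda_a)\big)+o_\PP(1).
\]
Here the eigenvalues within $O(L/N)$ of the endpoints of $I$ are negligible by the global law. Since $N^{-1}\#\{a:\lambda_a\in I\}\to\int_I\rho$ and $\nu$ is a probability, (ii) follows.

\emph{Item (iii).} Step 4 applies also to the sample without its first $k$ rows. By \eqref{infinity}, a limit of $s^{[k]}$ is determined by $E$ and its poles. Hence, by Step 1, the law of $(E,s,R)$ depends only on $c$, $H$ and the limiting law of $E$. In particular it is the same as for $\mathcal N(0,\Sigma)$ rows, which satisfy Condition \ref{clt}. For such rows $K$ is orthogonally invariant. The $w_a$ are then columns of a Haar matrix independent of the eigenvalues, and the marks are asymptotically i.i.d.\ standard Gaussian.

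In general, $R_N$ is the Stieltjes transform of the matrix measure $\sum_a(Nw_a(i)w_a(j))_{i,j\le k}\,\delta_{y_a}$, completed by a mass at the zero eigenvalue. Since $\Sine$ is simple, the convergence of $(s_N,R_N)$ yields that of the points together with their marks up to sign. This proves (iii) for admissible energies, and we conclude as in (i).

\emph{Item (iv).} Take $E$ uniform on $I$ and $M=1$. For large $N$, the expectation of the quantity in (iv) is $\ll\E[\#W_1\,\one\{d(E)>\delta^2/4\}]$. This tends to $0$ by \eqref{que} and the uniform integrability of $\#W_1$. \hfill$\lozenge$

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

We verify the two conditions for $x=(X_1,\dots,X_p)^T$. Szeg\H{o}'s theorem for integrable symbols \cite{TZ} states that $F^\Sigma$ converges weakly to the law $H$ of $2\pi f(\theta)$. Since $p^{-1}\Tr\Sigma=\E X_0^2=\int t\,dH(t)>0$, Condition \ref{cov} holds. For Condition \ref{clt} we use big and small blocks, as in \cite{MP}, but within a single row.

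\step{Step 1: Martingale approximation.}
Fix integers $\ell$ and $q$, and put $n=\ell+q$. For $1\le b\le p/n$, let $X^{(b)}$ be the vector of the $X_j$ with $(b-1)n+q<j\le bn$. Set
\[
\mathcal F_b=\mathcal G_{bn},\qquad P_b=\E(X^{(b)}|\mathcal F_{b-1}),\qquad D_b=X^{(b)}-P_b .
\]
Let $D\in\R^p$ have the blocks $D_b$, and zeros elsewhere. Let $R_1=\E(x-D)(x-D)^T$, and let $R_2$ be the block diagonal matrix with blocks $\E(P_bP_b^T)$ and zeros elsewhere. By \eqref{reg1} and the reverse martingale theorem, $\E(X_0|\mathcal G_{-q})\to0$ in $\mathbb L^2$. Given $\varepsilon>0$, we can therefore choose $q$ and then $\ell$ so that, for large $N$,
\begin{equation}\label{small}
\Tr R_1+\Tr R_2\le\varepsilon p .
\end{equation}

\step{Step 2: Deterministic directions.}
Let $v=v_N$ be deterministic, with $|v|$ bounded and $\max_j|v_j|\to0$. Denote its blocks by $v_{(b)}$. The variables $v_{(b)}^TD_b$ are martingale differences. They satisfy Lindeberg's condition because the $D_b$ are identically distributed and square integrable. Let $V_b$ be their conditional variances, $V=\sum_bV_b$ and $\tau^2=\E V$. Then
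\[
\E|V-\tau^2|\le\E\Big|\sum_bv_{(b)}^TU_bv_{(b)}\Big|+2v^TR_2v,
\]
where $U_b=\E(X^{(b)}X^{(b)T}|\mathcal F_{b-1})-\E(X^{(b)}X^{(b)T})$.

The first term tends to $0$, by the argument of Andrews \cite{An}. Indeed, by \eqref{reg2} and stationarity, $\E(U_b|\mathcal F_{b-r})\to0$ in $\mathbb L^1$ as $r\to\infty$, uniformly in $b$. The difference $U_b-\E(U_b|\mathcal F_{b-r})$ is a sum of finitely many stationary integrable martingale difference sequences. The weights multiplying their entries have a bounded sum of absolute values and a vanishing maximum, so the weighted sums tend to $0$ in $\mathbb L^1$ by truncation.

Stop the martingale at the last index at which $V_1+\dots+V_b\le\tau^2$. This is a stopping time, since the $V_b$ are predictable. Add an independent standard normal variable multiplied by the square root of the missing variance, and call the result $S$. Its total conditional variance is exactly $\tau^2$. The martingale central limit theorem \cite[Corollary 3.1]{HH}, with the Gaussian term divided into small independent parts, gives $\E e^{\ii S}-e^{-\tau^2/2}\to0$. Moreover,
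\[
\E(v^TD-S)^2\le\E|V-\tau^2|+2\E\max_bV_b\le2v^TR_2v+o(1).
\]
Finally, both $\E|v^Tx-v^TD|$ and $|(v^T\Sigma v)^{1/2}-\tau|$ are at most $(v^TR_1v)^{1/2}$. Therefore
\begin{equation}\label{cltbound}
\big|\varphi_N(v)-e^{-v^T\Sigma v/2}\big|\le2(v^TR_1v)^{1/2}+(2v^TR_2v)^{1/2}+o(1).
\end{equation}
Since the sequence $v_N$ was arbitrary, the last term is uniform over $|v|\le\Lambda$ and $\max_j|v_j|\le\delta_N$, for any $\Lambda$ and any $\delta_N\to0$.

\step{Step 3: Diffuse directions.}
If $v$ is diffuse, then $|v|$ is tight, and $\max_j|v_j|\to0$ in probability by \eqref{flat}. By \eqref{small}, $\E(v^TR_iv)\le C\varepsilon$ for $i=1,2$. Taking expectations in \eqref{cltbound}, we get
\[
\limsup_N\E\big|\varphi_N(v)-e^{-v^T\Sigma v/2}\big|\le4\sqrt{C\varepsilon}.
\]
As $\varepsilon$ is arbitrary, Condition \ref{clt} holds, and Theorem \ref{main} follows from Theorem \ref{general}. \hfill$\lozenge$

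\begin{thebibliography}{99}
\small
\bibitem{Ad} R. Adamczak (2011). On the Marchenko--Pastur and circular laws for some classes of random matrices with dependent entries. \emph{Electron. J. Probab.} 16.
\bibitem{Ag} A. Aggarwal (2019). Bulk universality for generalized Wigner matrices with few moments. \emph{Probab. Theory Related Fields} 173.
\bibitem{AW} M. Aizenman and S. Warzel (2015). On the ubiquity of the Cauchy distribution in spectral problems. \emph{Probab. Theory Related Fields} 163.
\bibitem{AEK} O. Ajanki, L. Erd\H{o}s and T. Kr\"uger (2019). Stability of the matrix Dyson equation and random matrices with correlations. \emph{Probab. Theory Related Fields} 173.
\bibitem{An} D. W. K. Andrews (1988). Laws of large numbers for dependent non-identically distributed random variables. \emph{Econometric Theory} 4.
\bibitem{BZ} Z. Bai and W. Zhou (2008). Large sample covariance matrices without independence structures in columns. \emph{Statist. Sinica} 18.
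\bibitem{BH} P. Bourgade and J. Huang (2026). Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{Che} Z. Che (2017). Universality of random matrices with correlated entries. \emph{Electron. J. Probab.} 22.
\bibitem{CL} G. Chen and X. Lyu (2026). Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
\bibitem{Da} B. Davis (1974). On the weak type $(1,1)$ inequality for conjugate functions. \emph{Proc. Amer. Math. Soc.} 44.
\bibitem{EHR} L. Erd\H{o}s, J. Henheik and V. Riabov (2025). Cusp universality for correlated random matrices. \emph{Comm. Math. Phys.} 406.
\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder (2019). Random matrices with slow correlation decay. \emph{Forum Math. Sigma} 7.
\bibitem{ESYY} L. Erd\H{o}s, B. Schlein, H.-T. Yau and J. Yin (2012). The local relaxation flow approach to universality of the local statistics for random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48.
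\bibitem{FMPW} Z. Fan, R. Ma, E. Paquette and Z. Wang (2026). Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.
\bibitem{GHW} A. Guionnet, J. Huang and X. Wang (2026). Bulk universality for polynomials of Wigner matrices. arXiv:2612.10014.
\bibitem{HH} P. Hall and C. C. Heyde (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.
\bibitem{KY} A. Knowles and J. Yin (2017). Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169.
\bibitem{LP} O. Ledoit and S. P\'ech\'e (2011). Eigenvectors of some large sample covariance matrix ensembles. \emph{Probab. Theory Related Fields} 151.
\bibitem{MM} R. Ma and T. Misiakiewicz (2026). The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.
\bibitem{MaPa} V. A. Mar\v{c}enko and L. A. Pastur (1967). Distribution of eigenvalues for some sets of random matrices. \emph{Math. USSR-Sb.} 1.
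\bibitem{Me} M. L. Mehta (2004). \emph{Random Matrices}, third edition. Elsevier.
\bibitem{MP} F. Merlev\`ede and M. Peligrad (2016). On the empirical spectral distribution for matrices with long memory and independent rows. \emph{Stochastic Process. Appl.} 126; arXiv:1406.1216.
\bibitem{PY} N. S. Pillai and J. Yin (2014). Universality of covariance matrices. \emph{Ann. Appl. Probab.} 24.
\bibitem{Ri} V. Riabov (2026). Loop equations characterize the Hua--Pickrell, Sine and Airy processes for all $\beta>0$. arXiv:2612.46321.
\bibitem{SB} J. W. Silverstein and Z. D. Bai (1995). On the empirical distribution of eigenvalues of a class of large dimensional random matrices. \emph{J. Multivariate Anal.} 54.
\bibitem{SC} J. W. Silverstein and S.-I. Choi (1995). Analysis of the limiting spectral distribution of large dimensional random matrices. \emph{J. Multivariate Anal.} 54.
\bibitem{TV} T. Tao and V. Vu (2012). Random covariance matrices: universality of local statistics of eigenvalues. \emph{Ann. Probab.} 40.
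\bibitem{TZ} E. E. Tyrtyshnikov and N. L. Zamarashkin (1998). Spectra of multilevel Toeplitz matrices: advanced theory via simple matrix relationships. \emph{Linear Algebra Appl.} 270.
\bibitem{Ya} P. Yaskov (2016). Necessary and sufficient conditions for the Marchenko--Pastur theorem. \emph{Electron. Commun. Probab.} 21.
\end{thebibliography}

\end{document}
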